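\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\supp}{\operatorname{spt}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\rest}{{\lfloor}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Riesz transforms of normed spaces]{Riesz transforms of normed spaces can be bounded on purely unrectifiable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large $s$ we construct a norm on some $\R^d$ such that the singular integral with kernel $x/\|x\|^{s+1}$ is $L^2$-bounded on a compact set of positive and finite $s$-dimensional measure and zero lower density. Thus the David-Semmes problem for general sets has a negative answer in finite dimensional normed spaces, and so does its counterpart for non-integer dimensions. The proof is based on exact equilibrium configurations whose density increases through arbitrarily many scales.
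\end{abstract}
\maketitle

\section{Introduction}

Let $0<s<d$. By an $s$-dimensional kernel we mean a locally Lipschitz function $K:\R^d\setminus\{0\}\to\R^m$ which is odd and homogeneous of degree $-s$. Such a kernel satisfies the standard Calder\'on-Zygmund estimates. For a finite measure $\mu$ we set
$$T\mu(x)=\int K(x-y)\,d\mu(y),\qquad T_\ve\mu(x)=\int_{|x-y|>\ve}K(x-y)\,d\mu(y),$$
the first integral being used only where it converges absolutely. The operator $T$ is bounded in $L^2(\mu)$ if the maps $f\mapsto T_\ve(f\mu)$ are bounded in $L^2(\mu)$ uniformly in $\ve>0$. The \emph{$s$-dimensional Riesz transform of a norm} $\|\cdot\|$ on $\R^d$ is the operator with kernel
\begin{equation}\label{kernel}
K(x)=\frac{x}{\|x\|^{s+1}}.
\end{equation}
This is the usual Riesz kernel multiplied by a positive even function of the direction.

A set $E$ with $0<\HH^s(E)<\infty$ has zero lower density if
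$$\liminf_{r\to0}r^{-s}\HH^s(E\cap B(x,r))=0\qquad\text{for all }x\in E.$$
For integer $s$ such a set is purely $s$-unrectifiable, because rectifiable sets have density one almost everywhere. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $s_0$ with the following property. For every real $s\geq s_0$ there exist an integer $d\leq 4s^{12}$, a norm on $\R^d$, and a compact set $E\subset\R^d$ with $0<\HH^s(E)<\infty$ and zero lower density, such that the $s$-dimensional Riesz transform of this norm is bounded in $L^2(\HH^s\rest_E)$. In particular, for Riesz transforms of norms,
\begin{enumerate}
\item[(i)] $L^2$-boundedness does not imply rectifiability when $s$ is an integer,
\item[(ii)] $L^2$-boundedness can hold on sets of positive and finite $\HH^s$ measure when $s$ is not an integer.
\end{enumerate}
\end{theorem}

For the Euclidean norm the opposite is expected. David and Semmes \cite{DS} asked if the boundedness of the Riesz transform on an Ahlfors-David (AD) regular set of integer dimension $s$ forces uniform rectifiability. The answer is positive for $s=1$ by Mattila, Melnikov and Verdera \cite{MMV}, and for $s=d-1$ by Nazarov, Tolsa and Volberg \cite{NToV1}. The remaining codimensions are treated in the recent preprint \cite{OA}. For general sets of finite measure, boundedness implies rectifiability when $s=1$, by the theorem of David and L\'eger \cite{Le}, and when $s=d-1$, by \cite{NToV2}. The latter result depends on the theorem of Eiderman, Nazarov and Volberg \cite{ENV}, which uses a maximum principle to exclude sets of zero lower density. For non-integer $s$, sets as in (ii) do not exist if $s<1$ \cite{Pr} or $s>d-1$ \cite{ENV}; see also \cite{MPV} and \cite{JNRT}. We refer to \cite{To2} for a survey.

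Theorem \ref{main} does not settle the Euclidean problem for general sets in the intermediate dimensions. It shows that a positive solution has to use the particular form of the Euclidean kernel. Oddness, homogeneity, the direction and size of the kernel, and the triangle inequality are not enough. Our norms are not smooth, and we do not know if $s$ can be taken small.

Several kernels are known to give bounded operators on purely unrectifiable sets. The kernel of Huovinen \cite{Hu} vanishes to second order on a line. Those of Jaye and Nazarov \cite{JN} and of Mateu and Prat \cite{MP} have the property that $T\sigma=0$ on $\supp\sigma$ when $\sigma$ is Lebesgue measure on a ball. Neither mechanism is available for \eqref{kernel}. Indeed $\langle K(x),x\rangle>0$, so that
\begin{equation}\label{virial}
\int\langle T\sigma(x),x\rangle\,d\sigma(x)=\frac12\iint\langle K(x-y),x-y\rangle\,d\sigma(x)\,d\sigma(y)>0
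\end{equation}
for every non-zero compactly supported positive measure for which the integrals converge. If we think of $T\sigma$ as a repulsive force, \eqref{virial} says that no bounded system is in equilibrium.

Our approach is to build a system in which everything but the outermost layer is in equilibrium. It consists of $N+1$ nested layers of small flat balls, and each layer is held in place by the previous one. From one layer to the next the size is divided by about $4$, but the mass only by $2.51^s$. Since $2.51^3<4^2$, the density grows so fast that the unbalanced outer layer becomes negligible as $N\to\infty$. Such systems are then inserted in a Cantor type construction modelled on the one in \cite{JN}, with a martingale argument in place of the exact cancellation used there.

The same construction has a consequence for smooth kernels in the plane. By expanding in Fourier series, every real $1$-dimensional kernel which is $C^\infty$ in $\C\setminus\{0\}$ can be written as
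\begin{equation}\label{planar}
K(z)=\re\frac{\phi(\bar z/z)}{z},
\end{equation}
where $\phi$ is analytic in the unit disc and smooth up to the boundary.

\begin{theorem}\label{plane}
If $\phi$ has a zero in the open unit disc, then the operator with kernel \eqref{planar} is bounded in $L^2(\HH^1\rest_E)$ for some purely unrectifiable compact set $E$ with $0<\HH^1(E)<\infty$.
\end{theorem}

For example, the kernel $(\re z)^3/|z|^4+t\re z/|z|^2$ corresponds to $\phi(\zeta)=(\zeta+3+4t)/4$. Its boundedness implies rectifiability for $t=0$ by Chousionis, Mateu, Prat and Tolsa \cite{CMPT} (see also the discussion in \cite{CT}), and for further values of $t$ by \cite{Ch} and \cite{CMT}. It does not for $t=-1$ \cite{Hu} and $t=-3/4$ \cite{JN}. Theorem \ref{plane} gives the negative answer for all $-1<t<-1/2$.

In Section 2 we reduce both theorems to the existence of almost balanced measures. Section 3 contains the construction of the norm, and Section 4 the equilibrium configurations and the proof of Theorem \ref{main}. Theorem \ref{plane} is proved in Section 5.

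We write $A\lesssim B$ when $A\leq CB$ for a constant $C$ whose allowed dependence is indicated in each section.

\section{A Cantor type construction}

We will use the non-doubling $T1$ theorem of Nazarov, Treil and Volberg in the following form; see \cite{NTV} and \cite{To1}. \emph{Let $K$ be an $s$-dimensional kernel and let $\mu$ be a finite measure with $\mu(B(x,r))\leq Cr^s$ for all $x$ and $r$. Suppose that for some $\lambda>1$,
\begin{equation}\label{bmo}
\inf_c\int_Q|T_\ve\mu-c|\,d\mu\leq C\mu(\lambda Q)\qquad\text{for all cubes $Q$ and all $\ve>0$}.
\end{equation}
Then $T$ is bounded in $L^2(\mu)$.} The weak boundedness property is automatic because $K$ is odd.

\begin{theorem}\label{cantor}
Let $K$ be an $s$-dimensional kernel, let $k$ be an integer with $s<k\leq d$, and let $C_0\geq1$. Suppose that for every $\eta>0$ there are an open ball $B$ of radius $r$ and a probability measure $\sigma$, with bounded density with respect to $\HH^k$ on a finite union of disjoint closed $k$-dimensional balls, such that
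\begin{gather}
\int|x-y|^{-s}\,d\sigma(y)\leq C_0\qquad\text{for all }x\in\R^d,\label{h1}\\
\sigma(B)\geq r^s/C_0,\label{h2}\\
\int|T\sigma|^2\,d\sigma\leq\eta\,\sigma(B).\label{h3}
\end{gather}
Then there is a compact set $E$ with $0<\HH^s(E)<\infty$ and zero lower density such that $T$ is bounded in $L^2(\HH^s\rest_E)$.
\end{theorem}

\begin{proof}
Constants here may depend on $K$, $s$, $d$ and $C_0$. For $i=1,2,\ldots$ take the pair $(\sigma,B)$ corresponding to $\eta=2^{-i}$ and repeat it $\lceil1/\sigma(B)\rceil$ times. This gives a sequence $(\sigma_j,B_j)$, with radii $r_j$, such that
\begin{equation}\label{sums}
\sum_j\sigma_j(B_j)=\infty,\qquad\sum_j\int|T\sigma_j|^2\,d\sigma_j\leq2.
\end{equation}
Choose $\Lambda_j>1$ with $\supp\sigma_j\subset B(0,\Lambda_j-1)$. As $k>s$, the function $T\sigma_j$ is continuous, and $\int T\sigma_j\,d\sigma_j=0$ by oddness.

\medskip
\noindent{\bf Discretization.} Fix $j$. By selecting points of lattices of mesh $h$ in the balls which carry $\sigma_j$, we obtain $h$-separated sets $Z$ whose normalized counting measures $\nu$ converge weakly to $\sigma_j$ as $h\to0$, with $\#Z$ comparable to $h^{-k}$. Then $\nu(B(x,r))\leq C_jr^k$ for $r\geq h$, and so
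$$\int_{0<|z-z'|<r}|z-z'|^{-s}\,d\nu(z')\leq C_j'\,r^{k-s}\qquad\text{for }z\in Z,\ r>0,$$
uniformly in $h$. Moreover $\tau=(\#Z)^{-1/s}=o(h)$. Consequently we can fix $h=h_j\leq1$ so small that the corresponding $Z_j\subset B(0,\Lambda_j-1)$, $\nu_j$ and $\tau_j$ have the following properties.
\begin{itemize}
\item[(a)] $4\tau_j\Lambda_{j+1}\leq2^{-j}\min(h_j,r_j)$.
\item[(b)] If $z\in Z_j$ and $|e(z')|\leq2\tau_j\Lambda_{j+1}$ for all $z'\in Z_j$, then
\begin{gather*}
\Bigl|\int_{z'\neq z}K(z-z'+e(z'))\,d\nu_j(z')-T\sigma_j(z)\Bigr|\leq2^{-j},\\
\int_{z'\neq z}|z-z'+e(z')|^{-s}\,d\nu_j(z')\leq2C_0.
\end{gather*}
\item[(c)] $\nu_j(B_j)\geq\sigma_j(B_j)/2$, and the integrals of $T\sigma_j$ and $|T\sigma_j|^2$ against $\nu_j$ differ by at most $2^{-j}$ from those against $\sigma_j$.
\end{itemize}

\medskip
\noindent{\bf The measure.} Put $L_1=1$ and $L_{j+1}=\tau_jL_j$. Let $\mu$ be the distribution of $x=\sum_jL_jz_j$, where the digits $z_j$ are independent with distributions $\nu_j$. By (a), $|\sum_{i\geq j}L_iz_i|\leq L_j\Lambda_j$. Hence, if the digits of $x$ and $y$ first differ at the place $j$, then
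\begin{equation}\label{shell}
L_jh_j/2\leq|x-y|\leq2L_j\Lambda_j.
\end{equation}
These intervals are pairwise disjoint, again by (a). Call a $j$-cell the set of points with prescribed $z_1,\ldots,z_j$. It has measure $L_{j+1}^s$. For $x\in\supp\mu$, let $A_j(x)$ be the set of points whose digits first differ from those of $x$ at the place $j$. By (b) and homogeneity,
\begin{equation}\label{shell2}
\Bigl|\int_{A_j(x)}K(x-y)\,d\mu(y)-T\sigma_j(z_j)\Bigr|\leq2^{-j},\qquad\int_{A_j(x)}\frac{d\mu(y)}{|x-y|^s}\leq2C_0.
\end{equation}

\medskip
\noindent{\bf Densities.} Let $x\in\supp\mu$ and $r>0$, and let $j$ be the least index with $r\geq L_jh_j/2$. Then $B(x,r)$ misses $A_i(x)$ for $i<j$, so $\mu(B(x,r))\leq2C_0r^s+L_{j+1}^s\lesssim r^s$. For $r=L_jh_j/4$ the ball meets only one $j$-cell, and $\mu(B(x,r))\leq2^{-js}r^s$. Thus the lower density of $\mu$ vanishes on $\supp\mu$. On the other hand, if $z_j\in B_j$ then
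$$\mu(B(x,3L_jr_j))\geq L_j^s\,\nu_j(B_j)\gtrsim(L_jr_j)^s$$
by \eqref{h2}. By \eqref{sums} and the Borel-Cantelli lemma this happens infinitely often for $\mu$-a.e.\ $x$. Note that $L_jr_j\to0$, since $r_j^s\leq C_0$. So the upper density of $\mu$ is bounded above and below $\mu$-a.e. By \cite[Theorem 6.9]{Ma} there is a compact set $E\subset\supp\mu$ with $\mu(E)>0$ on which $\mu$ and $\HH^s$ are comparable. It remains to verify \eqref{bmo}.

\medskip
\noindent{\bf Boundedness.} Let $\xi_j=T\sigma_j(z_j)-\int T\sigma_j\,d\nu_j$. These functions are independent, uniformly bounded and of mean zero, and the sum of their variances is at most $3$. A truncation at distance $\ve$ cuts at most one of the intervals \eqref{shell}. Therefore, by \eqref{shell2}, there is $J=J(\ve)$ such that
$$\Bigl|T_\ve\mu-\sum_{i\leq J}\xi_i\Bigr|\lesssim1\qquad\text{on }\supp\mu.$$
Let $Q$ be a cube with $\mu(Q)>0$, and let $j$ be the first place at which two points of $Q\cap\supp\mu$ have different digits. The terms with $i<j$ are constant on $Q\cap\supp\mu$, and the term $i=j$ is bounded. The sum of the terms with $j<i\leq J$ has mean square at most $3$ on each $j$-cell. The diameter of a $j$-cell is at most $2L_{j+1}\Lambda_{j+1}\leq L_jh_j/2$, which is at most the diameter of $Q$. So the $j$-cells which meet $Q$ lie in $\lambda Q$, with $\lambda=\lambda(d)$, and \eqref{bmo} follows.
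\end{proof}

\section{Construction of the norm}

From now on $s$ is large. Unless stated otherwise, constants are absolute, and $o(1)$ denotes a quantity which tends to $0$ as $s\to\infty$, uniformly in all other variables.

Let $k=\lfloor s\rfloor+1$, let $q$ be a power of $2$ with $s^6\leq q\leq2s^6$, and let $\F$ be the field with $q$ elements. Put $I=\F\times\F$ and $R=q^2$. Our space is
$$X=\Bigl\{x:I\to\R\ :\ \sum_ix(i)=0\Bigr\},\qquad d=\dim X=R-1.$$
We write $\langle x,y\rangle=\sum_ix(i)y(i)$, and we normalize the Euclidean norm by $|x|^2=R\langle x,x\rangle$. The usual norms of $\ell^1(I)$ and $\ell^\infty(I)$ are denoted by $\|\cdot\|_1$ and $\|\cdot\|_\infty$, and $\|\cdot\|_*$ is the norm on $X^*$ dual to $\|\cdot\|_1$. Let $e_i=\chi_{\{i\}}-1/R\in X$. Then $x=\sum_ix(i)e_i$ and $\langle x,e_i\rangle=x(i)$ for $x\in X$.

\medskip
\noindent{\bf The planes.} Choose one by one distinct non-trivial additive characters $\psi_1,\ldots,\psi_{2k}:\F\to\{\pm1\}$ so that no product of four distinct ones is trivial. This is possible because $q$ is much larger than $k^3$. Regard them as functions on $I$ which depend only on the first coordinate. Let $Y_0$ be the span of the first $k$ of them, $Y_1$ the span of the others, and $Y=Y_0\oplus Y_1$. The orthogonal projections $\Pi_0,\Pi_1$ onto $Y_0,Y_1$ satisfy
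\begin{equation}\label{diag}
R\,(\Pi_\epsilon e_i)(i)=k\qquad\text{for }i\in I,\ \epsilon\in\{0,1\}.
\end{equation}
For $y\in Y$, the mean of $y^4$ is at most three times the square of the mean of $y^2$. By H\"older's inequality and Cauchy-Schwarz,
\begin{equation}\label{Y}
\|y\|_1\leq|y|\leq2\|y\|_1,\qquad\|y\|_\infty\leq\sqrt{2k}\,|y|/R.
\end{equation}
Hence, by the Hahn-Banach theorem, a linear functional $g$ on $Y$ satisfies
\begin{equation}\label{ext}
|g(y)|\leq a|y|\text{ on }Y\quad\Longrightarrow\quad g\text{ extends to $X$ with }\|g\|_*\leq2a.
\end{equation}

\medskip
\noindent{\bf The centers.} Consider the polynomials $\sum_lc_l\xi^l$ over $\F$ of degree at most $\sqrt q$ with $c_4\in\{0,1\}$. With each one we associate a vector $u\in X$. Let $S_u\subset I$ be its graph, let $i_u=(c_2,c_3)\in I$, and set
$$u=e_{i_u}+\hat u,\qquad\hat u=\frac4{3q}\sum_{i\in S_u}e_i.$$
Let $V_\epsilon$ be the family of the vectors with $c_4=\epsilon$, and let $V=V_0\cup V_1$. Each $V_\epsilon$ has $\Delta=q^{\lfloor\sqrt q\rfloor}\geq e^{s^3}$ members, and $\|u\|_1\leq5$. Lemma \ref{lemphi} will show in particular that different polynomials give different vectors. A graph contains one point with each first coordinate, so $\hat u$ is orthogonal to $Y$. Thus
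\begin{equation}\label{eval}
\langle y,u\rangle=y(i_u)\qquad\text{for }y\in Y.
\end{equation}

We denote by $\E_u$ the average over $u\in V_0$ or over $u\in V_1$; the following formulas hold for both. Since $c_0$ is independent of $i_u$, the conditional mean of $\hat u$ given $i_u$ is zero. Hence
\begin{equation}\label{repr}
\E_u[u]=0,\qquad\E_u[x(i_u)]=0,\qquad\E_u[R\,x(i_u)\,u]=x\qquad\text{for }x\in X.
\end{equation}
The next lemma expresses $v/4$ as a barycenter of $V_\epsilon$, with weights whose $s$-th roots are close to $1$.

\begin{lemma}\label{lemW}
There is a symmetric function $W:V\times V\to[1/12,R]$ such that
$$\E_u[W(u,v)]=1,\qquad\E_u[W(u,v)\,u]=v/4\qquad\text{for all }v\in V.$$
\end{lemma}

\begin{proof}
We have $\hat u(i)=\frac4{3q}(\chi_{S_u}(i)-\frac1q)$. Let $H(i,j)=\E_u[\hat u(i)\hat u(j)]$. The values of a random polynomial at two distinct points are independent and uniform, because $c_0$ and $c_1$ are. So $H$ is the same for $V_0$ and $V_1$, $H(i,j)\leq0$ for $i\neq j$, and $R^2|H|\leq2q$. Also $H(\cdot,j)\in X$. Define
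$$W(u,v)=1+\frac R4\Bigl(e_{i_v}(i_u)+\hat v(i_u)+\hat u(i_v)-R\,H(i_u,i_v)\Bigr).$$
This is symmetric. Since $-4/3\leq R\hat u(i)\leq4q/3$, we get $W\leq R$, and $W\geq1-\frac14(1+\frac83)=\frac1{12}$ if $i_u\neq i_v$. If $i_u=i_v$ then $W\geq1$, as $R\,e_{i_v}(i_u)=R-1$.

Each of the four terms in the bracket has mean zero in $u$. Multiply them by $Ru$ and average. By \eqref{repr}, the first, second and fourth give $e_{i_v}$, $\hat v$ and $-RH(\cdot,i_v)$. The third gives $R\,\E_u[\hat u(i_v)\hat u]=RH(\cdot,i_v)$. The sum is $v$.
\end{proof}

\begin{lemma}\label{lemphi}
For distinct $u,v\in V$ there is $\vphi_{uv}\in X^*$ which vanishes on $Y$ and satisfies $\|\vphi_{uv}\|_*\leq1$, $\vphi_{uv}(u)=1$, $\vphi_{uv}(v)=0$, and
$$-o(1)\leq\vphi_{uv}(v')\leq\tfrac34+o(1)\qquad\text{for all }v'\in V\setminus\{u\}.$$
\end{lemma}

\begin{proof}
Let $S=S_u\setminus\{i_u,i_v\}$ and $\vphi(x)=\frac34\sum_{i\in S}x(i)$. Then $\vphi(e_i)=\frac34\chi_S(i)+O(1/q)$. Two different graphs have at most $\sqrt q$ common points, so $\vphi(\hat u)=1+o(1)$ and $\vphi(\hat v')=o(1)$ for $v'\neq u$. By \eqref{Y}, $|\vphi(y)|\leq o(1)|y|$ on $Y$. By \eqref{ext} we can subtract a functional of norm $o(1)$ to obtain $\vphi'_{uv}$ vanishing on $Y$. The matrix of the values of $\vphi'_{uv},\vphi'_{vu}$ at $u,v$ is the identity plus $o(1)$. So a combination $(1+o(1))\vphi'_{uv}+o(1)\vphi'_{vu}$ has all the required properties.
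\end{proof}

We now prescribe the norm near all the vectors which will appear as differences of points of our configuration. Put
$$c_0=1.002,\qquad\ell(t)=\frac{17}{16}+\frac{3t}4,\qquad\text{so that }\ \ell(1/4)=\frac54.$$

\begin{theorem}\label{norm}
There is a norm on $X$ such that $\|y\|=|y|/100$ on $Y$ and such that the following holds for $u,v\in V$ and $y\in Y$ with $|y|\leq1/s$.
\begin{itemize}
\item[(a)] If $u\neq v$, then $\|u-v+y\|=2$.
\item[(b)] If $0\leq t\leq1/15$, then $\|u-tv+y\|$ equals $\frac98+\frac t2$ when $u\neq v$, and $\frac98(1-t)$ when $u=v$.
\item[(c)] If $v\in V_\epsilon$, $u\in V_{1-\epsilon}$ and $|t-1/4|\leq1/s$, then
$$\frac1{\|u-tv+y\|^{s+1}}=\frac1{(c_0\ell(t))^{s+1}}\Bigl(W(u,v)-\frac{5R}{\ell(t)}\,(\Pi_\epsilon y)(i_u)\Bigr).$$
\end{itemize}
\end{theorem}

\begin{proof}
Let $\Omega$ be the set of all vectors $u-tv+y$ in (a), (b) and (c). Let $\Omega_{uv}$ be the convex set of the vectors in (c) for a given ordered pair $(u,v)$. Note that $\|x\|_1\leq11$ on $\Omega$.

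For fixed $0<b\leq a$, the functional $a\vphi_{uv}-b\vphi_{vu}$ takes the value $a$ at $u$ and the value $-b$ at $v$. Its other values on $V$ lie in
\begin{equation}\label{others}
\bigl[-\tfrac34b-o(1),\ \tfrac34a+o(1)\bigr].
\end{equation}
So the seminorm $N^{a,b}=\max_{u\neq v}|a\vphi_{uv}-b\vphi_{vu}|$ vanishes on $Y$ and satisfies $N^{a,b}(u-tv)=a+bt$ for $u\neq v$ and $0\leq t\leq1$. Let
$$N_0=\max\bigl(N^{1,1},N^{9/8,1/2}\bigr).$$
This seminorm has the values required in (a) and (b), and $N_0=\frac54+o(1)$ on each $\Omega_{uv}$. In particular $N_0\geq1$ on $\Omega$.

Next we cut off the corner of the unit ball of $N_0$ in the direction of $\Omega_{uv}$. Let $\ell_{uv}=\frac{17}{16}\vphi_{uv}-\frac34\vphi_{vu}$, so that $\ell_{uv}(u-tv+y)=\ell(t)$. We claim that
\begin{equation}\label{margin}
|\ell_{uv}|\leq0.97\,N_0
\end{equation}
at the vectors in (a) and (b), and on $\Omega_{u'v'}$ for $(u',v')\neq(u,v)$. In case (a) the quotient $|\ell_{uv}|/N_0$ is at most $29/32$. In case (b) it is at most $\ell(t)/(\frac98+\frac t2)<0.961$. On $\Omega_{u'v'}$, \eqref{others} gives $|\ell_{uv}|\leq\frac{17}{16}+\frac9{64}+o(1)$, and the quotient is at most $\frac{77}{80}+o(1)$. This proves \eqref{margin}.

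For $(u,v)$ as in (c), use \eqref{Y} and \eqref{ext} to extend $y\mapsto5R(\Pi_\epsilon y)(i_u)$ from $Y$ to a functional $G$ on $X$ with $\|G\|_*\lesssim\sqrt s$. After subtracting $G(u)\vphi_{uv}+G(v)\vphi_{vu}$, we may assume that $G(u)=G(v)=0$. Put
$$F=W(u,v)-\frac G{\ell_{uv}},\qquad h_{uv}=c_0\,\ell_{uv}\,F^{-1/(s+1)}.$$
The function $h_{uv}$ is homogeneous of degree one. It is convex on the cone $\{\ell_{uv}>0,\ F>0\}$, because $z\mapsto(W(u,v)-z)^{-1/(s+1)}$ is convex. Statement (c) says that the norm equals $h_{uv}$ on $\Omega_{uv}$. On this set $G=o(1)$ and $1/13\leq F\leq2R$. As $R\leq4s^{12}$, it follows that
\begin{equation}\label{above}
F^{-1/(s+1)}=1+o(1),\qquad h_{uv}=\tfrac54c_0+o(1)>N_0\qquad\text{on }\Omega_{uv}.
\end{equation}
The differential of $h_{uv}$ at a point $x_0\in\Omega_{uv}$ is the linear functional
\begin{align*}
L&=c_0F(x_0)^{-1/(s+1)}\Bigl(\ell_{uv}+\frac{G-(G(x_0)/\ell_{uv}(x_0))\,\ell_{uv}}{(s+1)F(x_0)}\Bigr)\\
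&=(c_0+o(1))\,\ell_{uv}+O(1/s)\,G.
\end{align*}
The last term has norm $O(s^{-1/2})$. Therefore $|L(y)|\leq o(1)|y|$ on $Y$, and $|L|<N_0$ wherever \eqref{margin} applies. On $\Omega_{uv}$ we have $0<L\leq h_{uv}$ by convexity, with equality at $x_0$. Let $N_1$ be the supremum of $|L|$ over all $(u,v)$ and $x_0$. By \eqref{above}, the seminorm $\max(N_0,N_1)$ satisfies (a), (b) and (c), and it is at most $o(1)|y|$ on $Y$.

Finally let $N_2$ be the supremum of all functionals $g$ with $\|g\|_*\leq1/50$ and $|g(y)|\leq|y|/100$ on $Y$. By \eqref{Y} and \eqref{ext}, $\|x\|_1/100\leq N_2(x)\leq\|x\|_1/50$ on $X$, and $N_2(y)=|y|/100$ on $Y$. Thus $N_2<1$ on $\Omega$, and $\max(N_0,N_1,N_2)$ is the required norm.
\end{proof}

\section{Equilibrium configurations}

In this section $K$ is the kernel \eqref{kernel} of the norm in Theorem \ref{norm}. The indices of $V_j$, $Y_j$ and $\Pi_j$ are taken modulo $2$.

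Let $\gamma=(s+1-k)/2\in[0,1/2)$. Let $\omega_{j,\rho}$ be the probability measure on the ball $\{w\in Y_j:|w|\leq\rho\}$ with density proportional to $(\rho^2-|w|^2)^\gamma$, and let $\omega_{j,0}$ be the Dirac mass at $0$. It is classical that
\begin{equation}\label{self}
\int\frac{w-w'}{|w-w'|^{s+1}}\,d\omega_{j,\rho}(w')=\frac{C_s}{\rho^{s+1}}\,w\qquad\text{for }w\in Y_j,\ |w|\leq\rho.
\end{equation}
For integer $s$ this is Newton's formula for the field inside a homogeneous ball, and for other $s$ see \cite{BIK}. Differentiating at $w=0$ gives $C_s=\Gamma(1-\gamma)\Gamma(\frac k2+1+\gamma)/\Gamma(\frac k2+1)\lesssim\sqrt s$.

Fix $N\geq1$ and put
$$\beta=2.51,\qquad m_j=\beta^{-sj},\qquad\delta=s^{-10}.$$
Our configuration depends on parameters $t_j,\alpha_j,\alpha_j',\rho_j$, $1\leq j\leq N$, in the box
\begin{equation}\label{box}
|t_j-1/4|\leq\delta,\qquad|\alpha_j|\leq\delta,\qquad|\alpha_j'|\leq\delta,\qquad0\leq\rho_j\leq\delta.
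\end{equation}
Set $\alpha_0=\alpha_0'=0$, $\rho_0=\delta$, $r_0=1$, and
$$r_j=t_1\cdots t_j,\qquad D_j=\alpha_j\Pi_j+\alpha_j'\Pi_{j+1}.$$
The $j$-th layer $\sigma_j$ is $m_j$ times the distribution of
\begin{equation}\label{point}
x=r_j(v+D_jv+w),
\end{equation}
where $v$ is uniform in $V_j$ and $w$ is independent of $v$ with distribution $\omega_{j,\rho_j}$. So $\sigma_j$ is carried by $\Delta$ balls parallel to $Y_j$. Let $\sigma=\sum_{j=0}^N\sigma_j$.

Since $|v|\leq5q$, we have $|D_jv+w|\leq1/(2s)$. Take two points in different balls, and divide their difference by the larger of the two scales $r_j$. Up to sign, the result is one of the vectors in Theorem \ref{norm}. Case (a) occurs within a layer, case (c) for consecutive layers, and case (b) otherwise. In particular the balls are disjoint.

\begin{theorem}\label{equil}
For every $N$ the parameters can be chosen in \eqref{box} so that $T\sigma=0$ on $\supp\sigma_j$ for $1\leq j\leq N$, and so that all $\rho_j$ are bounded below by a positive number depending only on $s$.
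\end{theorem}

Let $\cA$ be the algebra of operators on $X$ spanned by $\mathrm{Id}$, $\Pi_0$ and $\Pi_1$. For $1\leq j\leq N$ put
$$P_j=\frac{m_{j-1}}{(c_0\ell(t_j)\,r_{j-1})^{s+1}},\qquad g_j=\frac5{\ell(t_j)}=4+o(1),\qquad\kappa_j=k\,g_j\,\alpha_{j-1}'.$$

\begin{lemma}\label{force}
Let $1\leq j\leq N$ and let $x$ be as in \eqref{point}. The contribution to $T\sigma(x)$ of the balls which do not contain $x$ equals $P_jr_j(Q_jv-b_jw)$, where
\begin{align*}
Q_j&=(1-\kappa_j)(\mathrm{Id}+D_j)-(\mathrm{Id}+D_{j-1})\Bigl(\frac1{4t_j}\mathrm{Id}+g_j\alpha_j\Pi_j\Bigr)+M_j,\\
b_j&=g_j(1+\alpha_{j-1}')-1+\kappa_j-a_j.
\end{align*}
Here $M_j\in\cA$ and $a_j\in\R$ are continuous functions of the parameters, independent of $v$ and $w$. There is an absolute $c>0$ such that $a_j$ and the eigenvalues of $M_j$ have modulus at most $\eta=e^{-cs}$.
\end{lemma}

\begin{proof}
We start with the layer $j-1$. Write $x=r_j(v+y)$ with $y=D_jv+w$, and let $x'=r_{j-1}(u+D_{j-1}u+w')$ be a point of that layer. Since $\Pi_jw'=0$ and $\Pi_jD_{j-1}u=\alpha'_{j-1}\Pi_je_{i_u}$, Theorem \ref{norm}(c) and \eqref{diag} give
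\begin{equation}\label{weight}
\frac{m_{j-1}}{\|x-x'\|^{s+1}}=P_jF,\qquad F=W(u,v)-\kappa_j+g_jt_jR\,(\Pi_jy)(i_u).
\end{equation}
The weight $F$ does not depend on $w'$, and $w'$ has mean zero. By Lemma \ref{lemW} and \eqref{repr},
$$\E_u[F]=1-\kappa_j,\qquad\E_u[Fu]=\frac v4+g_jt_j\Pi_jy.$$
Therefore
$$T\sigma_{j-1}(x)=P_jr_j\Bigl((1-\kappa_j)(v+y)-(\mathrm{Id}+D_{j-1})\Bigl(\frac v{4t_j}+g_j\Pi_jy\Bigr)\Bigr).$$
As $\Pi_jy=\alpha_j\Pi_jv+w$, this is the stated expression without $M_j$ and $a_j$.

It remains to show that each of the other layers contributes $P_jr_j(Mv+aw)$, with $M\in\cA$ and $a$ small. First we average \eqref{weight} over $x$ instead of $x'$. By \eqref{eval}, $(\Pi_jy)(i_u)=\alpha_j(\Pi_ju)(i_v)+\langle w,u\rangle$. Using the symmetry of $W$ and the rotation invariance of $\omega_{j,\rho_j}$, we obtain $\E_{v,w}[F]=1-\kappa_j$ and
$$\E_{v,w}[F\,(v+y)]=(\mathrm{Id}+D_j)\Bigl(\frac u4+g_jt_j\alpha_j\Pi_ju\Bigr)+g_jt_j\frac{\E_w|w|^2}k\,\Pi_ju.$$
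Replacing $j$ by $j+1$, we see that the contribution of the layer $j+1$ to $T\sigma(x)$ has the required form. For a layer $i\neq j\pm1$, the distance from $x$ to a point of the ball with label $u$ depends only on whether $u=v$, by Theorem \ref{norm}(a),(b). Since the vectors of $V_i$ add up to zero, these contributions also have the required form.

The norms in Theorem \ref{norm}(b) are at least $1$, and $c_0\ell(t_j)\leq1.253$. So the above computations bound the coefficients $M$ and $a$ coming from the layer $i$ by a constant times
$$\frac{m_i}{m_{j-1}}\Bigl(\frac{1.253\,r_{j-1}}{\max(r_i,r_j)}\Bigr)^{s+1}\frac{\max(r_i,r_j)}{r_j}.$$
For $i=j$ there is an extra factor $2^{-s-1}$, by Theorem \ref{norm}(a). Up to a constant, the resulting bounds are
\begin{align*}
&(2.507/\beta)^s&&\text{for }i=j,\\
&(5.02/\beta^{n+1})^s&&\text{for }i=j+n,\ n\geq1,\\
&\bigl(1.253\,(0.26\beta)^n\bigr)^s&&\text{for }i=j-1-n,\ n\geq1.
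\end{align*}
We have $2.507<\beta$, $5.02<\beta^2$ and $1.253\cdot0.26\,\beta<1$. Hence the sum is at most $e^{-cs}$ for large $s$, uniformly in $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equil}]
By \eqref{self}, the ball containing $x$ contributes to $T\sigma(x)$ the vector $100^{s+1}C_sm_j\Delta^{-1}(\rho_jr_j)^{-s-1}r_jw$. In view of Lemma \ref{force}, it is enough to solve
\begin{equation}\label{system}
Q_j=0,\qquad\rho_j^{s+1}=\frac{C_s}{b_j\,\beta^s\Delta}\Bigl(\frac{100\,c_0\,\ell(t_j)}{t_j}\Bigr)^{s+1},\qquad1\leq j\leq N.
\end{equation}
Take a point of the box \eqref{box} and freeze $g_j$, $M_j$ and $a_j$ at their values at that point. We solve the resulting equations for new parameters, successively for $j=1,\ldots,N$. Let $\mu^\perp,\mu,\mu'$ be the eigenvalues of $M_j$ on $Y^\perp,Y_j,Y_{j+1}$, and write $\tau=1/(4t_j)$. On $Y^\perp$ the equation $Q_j=0$ reads
$$\tau=1-\kappa_j+\mu^\perp.$$
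Subtracting this from the equations on $Y_{j+1}$ and on $Y_j$, we get
\begin{align*}
(1-\kappa_j)\,\alpha_j'&=\tau\alpha_{j-1}+\mu^\perp-\mu',\\
\bigl(g_j(1+\alpha_{j-1}')-1+\kappa_j\bigr)\,\alpha_j&=-\tau\alpha_{j-1}'+\mu-\mu^\perp.
\end{align*}
Suppose that $|\alpha_{j-1}|\leq4\eta$ and $|\alpha_{j-1}'|\leq7\eta$, as is the case for $j=1$. Then $\kappa_j=O(s\eta)$ and $\tau=1+O(s\eta)$, and the coefficient of $\alpha_j$ is $3+o(1)$. Hence
$$|\alpha_j'|\leq(6+o(1))\eta\leq7\eta,\qquad|\alpha_j|\leq(3+o(1))\eta\leq4\eta,$$
and the induction continues. Also $b_j=3+o(1)$, so the second equation in \eqref{system} determines $\rho_j$. It is bounded below in terms of $s$ only, and $\rho_j\lesssim\Delta^{-1/(s+1)}$, which is much smaller than $\delta$.

Since $s\eta=o(\delta)$, the new parameters lie in the box. They depend continuously on the old ones. A fixed point, which exists by Brouwer's theorem, solves \eqref{system}.
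\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Now $s$ is fixed, and constants may depend on $s$ but not on $N$. Let $\sigma$ be as in Theorem \ref{equil}, and put $\theta_j=m_j/r_j^s$. Then $\theta_j/\theta_{j-1}=(\beta t_j)^{-s}\geq2$. As $k>s$ and the $\rho_j$ are bounded below,
$$\int|x-y|^{-s}\,d\sigma(y)\lesssim\sum_{j=0}^N\theta_j\lesssim\theta_N\qquad\text{for all }x\in X.$$
The total mass of $\sigma$ lies between $1$ and $2$, and the layer $0$ is at distance $\gtrsim1$ from the others. So $|T\sigma|\lesssim1$ on $\supp\sigma_0$, while $T\sigma=0$ on the rest of $\supp\sigma$.

Normalize $\sigma$ to be a probability measure, and let $\widetilde\sigma$ be its image under the dilation by $\theta_N^{1/s}$. Then $\widetilde\sigma$ satisfies \eqref{h1} with a constant independent of $N$, and $\int|T\widetilde\sigma|^2\,d\widetilde\sigma\lesssim\theta_N^{-2}$. The last layer of $\widetilde\sigma$ lies in an open ball $B$ of radius $Cr_N\theta_N^{1/s}=Cm_N^{1/s}$, and $\widetilde\sigma(B)\geq m_N/2$. This gives \eqref{h2}. Finally,
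$$\frac1{\widetilde\sigma(B)}\int|T\widetilde\sigma|^2\,d\widetilde\sigma\lesssim\frac{r_N^{2s}}{m_N^3}\leq\Bigl(\bigl(\tfrac14+\delta\bigr)^2\beta^3\Bigr)^{sN}.$$
This tends to $0$ as $N\to\infty$, because $\beta^3<15.82$. So \eqref{h3} holds, and Theorem \ref{cantor} applies.
\end{proof}

\begin{rem}
Let $s$ be an integer, so that $k=s+1$. For the Euclidean kernel, the divergence of $K$ along a $k$-plane with orthogonal projection $\Pi$ is $k\,|x-\Pi x|^2/|x|^{s+3}\geq0$. Hence no positive external mass can produce the compressing field $-b_jw$ of Lemma \ref{force}. This is the step of the construction which has no Euclidean analogue.
\end{rem}

\section{Proof of Theorem \ref{plane}}

Suppose that $\phi(\tau)=0$ with $|\tau|<1$. Let $Lz=z-\bar\tau\bar z$, and consider the ellipse $U=\{z:|Lz|\leq1\}$. Put $\widetilde K(z)=\phi(\bar z/z)/z$. Fix $z$ in the interior of $U$. For $e=e^{i\theta}$, let $\rho(e)$ be the distance from $z$ to $\partial U$ in the direction $e$. The roots of the quadratic equation $|L(z+te)|^2=1$ are $\rho(e)$ and $-\rho(-e)$, so
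$$\rho(-e)-\rho(e)=2\re(Lz/Le).$$
Write $\zeta=e^{-2i\theta}$, so that $Le=e(1-\bar\tau\zeta)$ and $\widetilde K(e)=\phi(\zeta)\bar e$. Using polar coordinates at $z$ and Cauchy's formula,
\begin{align*}
\int_U\widetilde K(z-w)\,dA(w)&=\int_0^\pi\widetilde K(e)\bigl(\rho(-e)-\rho(e)\bigr)\,d\theta\\
&=Lz\int_0^\pi\frac{\zeta\,\phi(\zeta)}{1-\bar\tau\zeta}\,d\theta+\overline{Lz}\int_0^\pi\frac{\phi(\zeta)}{1-\tau\bar\zeta}\,d\theta\\
&=\pi\,\phi(\tau)\,\overline{Lz}=0.
\end{align*}
Taking real parts, the normalized area measure $\sigma$ on $U$ satisfies $T\sigma=0$ $\sigma$-a.e. Thus the hypotheses of Theorem \ref{cantor} hold with $s=1$ and $k=d=2$, with this measure and a fixed disc $B\supset U$ for every $\eta$. \qed

\end{document}
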